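\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmlet}{Theorem}
\renewcommand{\thethmlet}{\Alph{thmlet}}
\newtheorem{corlet}[thmlet]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\nt}{\operatorname{int}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\hooksymp}{\overset{s}{\hookrightarrow}}

\title{On Symplectic Ball Packings of K\"ahler Manifolds\\ in Higher Dimensions}
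\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,\omega)$ be a compact K\"ahler manifold of complex dimension $n\geq 3$ with Seshadri constant $\eps$. We prove that balls of areas $R_1\geq\dots\geq R_k$ admit a symplectic packing into $M$ whenever their total volume is less than that of $M$ and $R_1+R_2<\eps$. For projective space this is the conjecture of Siegel and Yao, recently proved by OpenAI. Thus, among K\"ahler manifolds with a given Seshadri constant, none has packing obstructions beyond those of projective space and its own volume.

We deduce an explicit bound, optimal in every dimension $n\geq3$, for the number of equal balls from which on $M$ is fully packed. We also solve the ball packing problem for a large class of convex toric domains, and for projective manifolds of positive sectional genus which are covered by lines. The main tools are: (i) transcendental Okounkov bodies, (ii) a degeneration of linear series along genus one curves through the center of the largest ball, and (iii) OpenAI's Hamiltonian comparison lemma.
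\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and main results}

Ball packing problems are among the oldest tests of how far symplectic geometry is from volume preserving geometry. Let $B^{2n}(R)=\{\pi|z|^2\leq R\}\subset\C^n$ be the closed ball of area $R$. For a $2n$-dimensional symplectic manifold we put $\Vol(M)=\int_M\omega^n$, so that $\Vol(B^{2n}(R))=R^n$. We ask for which $R_1,\dots,R_k>0$ there is a symplectic embedding
\begin{equation}\label{eq:packing}
\bigsqcup_{i=1}^k B^{2n}(R_i)\hooksymp M .
\end{equation}
Throughout, the areas are ordered as $R_1\geq\dots\geq R_k$, with $R_2:=0$ if $k=1$, and an embedding of a compact set means an embedding of a neighborhood.

When $M$ is a ball of dimension at least six, the answer was conjectured by Siegel and Yao \cite[Conj.~A]{SY}. Necessity goes back to Gromov, and sufficiency was established very recently.

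\begin{theorem}[\cite{Gr,OA1}]\label{thm:ball}
For $n\geq3$, a packing \eqref{eq:packing} of $M=\nt B^{2n}(R)$ exists if and only if $\sum_iR_i^n<R^n$ and $R_1+R_2<R$.
\end{theorem}

\noindent This is false in dimension four, where for instance five equal balls fit only if their area is less than $\tfrac25R$ (see \cite{Gr,MP,Bi97}).

For general targets, the known results mostly concern large numbers of small balls. Biran \cite{Bi99} in dimension four, and Buse and Hind \cite{BH} in all dimensions, showed that a closed manifold with rational symplectic class is fully packed by any sufficiently large number of equal balls. For polarized projective manifolds of dimension at least three, the qualitative Nagata--Biran--Szemberg conjecture, proved in \cite{OA2}, gives an algebraic version of this. There are also special K\"ahler manifolds, such as tori and hyperk\"ahler manifolds, for which volume is the only obstruction \cite{EV}.

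The evidence for the conjecture given in \cite[\S7]{SY} is an index computation: above dimension four, it is very expensive for a pseudoholomorphic curve to pass through many balls. This suggests that Theorem~\ref{thm:ball} is one instance of a general phenomenon. We confirm this for all K\"ahler manifolds.

Let $(M,\omega)$ be a compact connected K\"ahler manifold. Its \emph{Seshadri constant} $\eps(M,\omega)$ is the supremum of those $t$ for which, for some point of $M$, the class $\pi^*[\omega]-t[E]$ is K\"ahler on the blowup $\pi:\widetilde M\to M$ at that point. Here $E$ is the exceptional divisor. This number is positive and is a lower bound for the Gromov width \cite{MP}. For $\CP^n$ with lines of area $R$ it equals $R$.

Our main result is the following.

\begin{thmlet}\label{thm:main}
Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n\geq3$. A packing \eqref{eq:packing} exists whenever
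\[
R_1^n+\dots+R_k^n<\Vol(M)\qquad\text{and}\qquad R_1+R_2<\eps(M,\omega).
\]
\end{thmlet}

\noindent There is no rationality assumption on $[\omega]$ and no restriction on $k$. Projective space shows that $\eps(M,\omega)$ cannot be replaced by any larger multiple of it, and $\CP^2$ shows that $n\geq3$ is needed. In general the conditions are sufficient but not necessary.

Let $v(M,k)$ be the supremal fraction of the volume of $M$ which can be filled by $k$ equal balls.

\begin{corlet}\label{cor:equal}
For $M$ as in Theorem~\ref{thm:main}, we have $v(M,k)=1$ for all $k\geq 2^n\Vol(M)/\eps(M,\omega)^n$. If $[\omega]=c_1(L)$ for an ample line bundle $L$, then $v(M,k)=1$ for all $k\geq(2n)^nL^n$, and for all $k\geq2^nL^n$ if $L$ is also globally generated.
\end{corlet}

\noindent The first bound is optimal, since $v(\CP^n,k)=k/2^n$ for $2\leq k\leq2^n$. Its algebraic counterpart is false. Indeed, nine points of $\CP^3$ lie on a quadric, and this prevents the corresponding class on the blowup from being nef once $9R^2>2$, which happens before $9R^3=1$.

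\subsubsection*{Toric domains and other targets}

Let $\mu:\C^n\to\R^n_{\geq0}$ be the moment map, $\mu_j=\pi|z_j|^2$, and put $X_\Omega=\mu^{-1}(\Omega)$. Theorem~\ref{thm:main} will be deduced from a finer statement about toric domains.

\begin{thmlet}\label{thm:toric}
Let $n\geq3$, and let $\Omega$ be a bounded convex subset of $\R^n_{\geq0}$ which is open in $\R^n_{\geq0}$ and contains the simplex $\{\sum_j\mu_j/a_j<1\}$, where $0<a_1\leq\dots\leq a_n$. Put
\[
b=\max\Big\{\frac{a_{n-2}}2,\ \min\Big(\frac{a_{n-1}}2,\frac{a_n}3\Big)\Big\}.
\]
A packing \eqref{eq:packing} of $X_\Omega$ exists whenever
\[
\sum_iR_i^n<\Vol(X_\Omega),\qquad R_1<a_1,\qquad \frac{R_2}{b}+\frac{R_1-R_2}{a_n}<1 .
\]
\end{thmlet}

\noindent When all the $a_j$ equal $a$, the last condition reads $R_1+R_2<a$.

For many domains these conditions are also necessary. Call a subset of $\R^n_{\geq0}$ \emph{downward closed} if it is preserved by decreasing any coordinate. Call $X_\Omega$ a \emph{convex toric domain} if $\Omega$ is bounded, convex, open in $\R^n_{\geq0}$ and downward closed. Its \emph{widths} are the numbers $a_j=\sup_\Omega\mu_j$, which we order increasingly.

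\begin{corlet}\label{cor:toric}
Let $X_\Omega$ be a convex toric domain of dimension $2n\geq6$.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $a_{n-2}\geq2a_1$, or that $a_{n-1}\geq2a_1$ and $a_n\geq3a_1$. Then a packing \eqref{eq:packing} of $X_\Omega$ exists if and only if $\sum_iR_i^n<\Vol(X_\Omega)$ and $R_1<a_1$.
\item Suppose that $X_\Omega$ is an ellipsoid with $a_{n-2}=a_n$. Then a packing \eqref{eq:packing} of $X_\Omega$ exists if and only if $\sum_iR_i^n<a_1\cdots a_n$, $R_1<a_1$ and $R_1+R_2<a_n$.
\end{enumerate}
\end{corlet}

The same method gives complete answers for a large class of closed manifolds.

\begin{thmlet}\label{thm:lines}
Let $M$ be a smooth projective variety of dimension $n\geq3$, embedded in a projective space whose lines have area $1$. Assume that its generic linear curve section has positive genus. Then a packing \eqref{eq:packing} exists whenever $\sum_iR_i^n<\deg M$ and $R_1<1$. If $M$ is covered by lines, these conditions are also necessary.
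\end{thmlet}

\noindent The genus assumption excludes only projective spaces, quadrics and rational scrolls.

\begin{remark}\label{rmk:credit}
The source of flexibility in this paper is taken from \cite{OA1}. We quote its comparison lemma as Lemma~\ref{lem:comparison}. The way this lemma is inserted along a handle, which we reprove in Proposition~\ref{prop:handle}, is also from there, as is the use of intersections of quadrics. Punctured tori already drive Guth's embeddings \cite{Gu}.

In \cite{OA1} the required fibrations come from three explicit degenerations of projective space, with dimension six treated separately. Here they come from a dimension count in a linear series, which applies to every target and covers the three cases at once. In particular we do not use the sufficiency part of Theorem~\ref{thm:ball}.

Filling a projective manifold by toric pieces read off from Okounkov bodies is due to Kaveh \cite{Ka} and Witt Nystr\"om \cite{WN}. Proposition~\ref{prop:filling} adapts the gluing argument of \cite{WN} to arbitrary K\"ahler classes.
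\end{remark}

\subsection{Open problems}
Two natural strengthenings are out of reach of our argument.

\subsubsection*{General symplectic manifolds}
The complex structure enters the proof through the convexity of Okounkov bodies, for which we know no symplectic substitute.

\begin{question}
Does Theorem~\ref{thm:main} hold for every connected symplectic manifold of dimension at least six, with the Gromov width in place of the Seshadri constant?
\end{question}

\subsubsection*{Large balls}
Beyond the range of Theorem~\ref{thm:main}, there can be obstructions involving more than two balls.

\begin{example}
Let $M=\CP^2\times\CP^1$, with lines of area $1$ in both factors. Then $\Vol(M)=3$, and any three balls of area less than $1$ can be packed. Exactly one rational curve of bidegree $(2,1)$ passes through four generic points, so Gromov's argument gives $R_1+\dots+R_4<3$. Volume alone would allow four balls of area $0.9$.
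\end{example}

\begin{question}
Are ball packings of rational scrolls, and of the ellipsoids not covered by Corollary~\ref{cor:toric}, determined by volume and by the areas of rational curves through generic points?
\end{question}

\subsection{Sketch of proof of main theorem}

After some preliminaries on K\"ahler potentials in \S\ref{sec:potentials}, the proof combines three statements.

\begin{itemize}
\item Consider a toric fibration over a surface of positive genus, in which the area of the base is a concave function of the fiber moments. Balls which fit in the fiber direction can be packed into it subject only to volume. This is \S\ref{sec:handle}.
\item Such fibrations arise from linear series. Expand the sections along a generic member of a family of curves of positive genus, and take the convex hull of the leading exponents. Concavity is then automatic, and no volume is lost because the number of exponents is the dimension of the series. This is \S\ref{sec:degeneration}.
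\item Almost all of $M$ is filled by a domain $X_\Omega$ with $\Omega$ convex and containing a simplex of size almost $\eps(M,\omega)$. We place the largest ball at the origin, and apply the previous step to polynomials vanishing there to the corresponding order. The curves are cut out by hyperplanes and two quadrics through the origin. A quadric costs two units of degree and returns one unit of vanishing, which produces the condition $R_1+R_2<\eps(M,\omega)$. Two quadrics in three-space meet in a curve of genus one, and this is the only place where $n\geq3$ is used. This is \S\ref{sec:main}.
\end{itemize}

\noindent The remaining statements are proved in \S\ref{sec:sharp}.

\section{K\"ahler potentials and toric domains}\label{sec:potentials}

Put $\theta_j=\arg(z_j)/2\pi$, so that $\omega_\std=\sum_jd\mu_j\wedge d\theta_j$. We normalize $d^c$ by $d^c\log|z_j|^2=d\theta_j$. A \emph{K\"ahler potential} is a smooth strictly plurisubharmonic function. A function on a K\"ahler manifold is \emph{$\omega$-psh} if its sum with each local potential of $\omega$ is plurisubharmonic.

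We write $|p|$ for the sum of the coordinates of a vector $p\geq0$, and $|\Omega|$ for Lebesgue measure. Thus $\Vol(X_\Omega)=n!\,|\Omega|$. If a convex polytope $\Pi\subset\R^n_{\geq0}$ contains a neighborhood of $0$ in $\R^n_{\geq0}$, then
\[
\Pi^-:=\bigcup_{0<\lambda<1}\lambda\Pi
\]
is its interior relative to $\R^n_{\geq0}$.

\begin{lemma}\label{lem:toric}
Let $U$ be $\C^n$ or $\C^n\setminus\{0\}$. Let $\phi=f(s_1,\dots,s_n)$, with $s_j=|z_j|^2$, be a K\"ahler potential on $U$, where $f$ is smooth and all $\partial_jf>0$.
\begin{enumerate}[label=(\alph*)]
\item The map $\Psi(z)=\big(z_j\sqrt{\partial_jf/\pi}\big)_j$ is a symplectic embedding of $(U,dd^c\phi)$ into $\C^n$. It satisfies $\mu_j\circ\Psi=s_j\partial_jf$ and $\Psi^*\sum_j\mu_jd\theta_j=d^c\phi$.
\item Let $U=\C^n$ and $f=\frac1N\log\sum_{\alpha\in A}c_\alpha s^\alpha$, where $c_\alpha>0$ and $A\subset\Z^n_{\geq0}$ is a finite set containing $0,e_1,\dots,e_n$. Then the image of $\Psi$ is $X_{\Pi^-}$, where $\Pi=\frac1N\conv(A)$.
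\end{enumerate}
\end{lemma}

\begin{proof}
The formulas in (a) follow from $d^c\phi=\sum_js_j\partial_jf\,d\theta_j$. The map $\Psi$ preserves arguments and the set $J$ of indices of nonzero coordinates. On $(\C^*)^J$, the map $\mu\circ\Psi$ is the gradient of a strictly convex function of the $\log s_j$. Hence $\Psi$ is injective. In case (b) the image of this gradient is the interior of $\Pi\cap\R^J$ in $\R^J$ (see \cite[\S4.2]{Fu}), and the union of these interiors is $\Pi^-$.
\end{proof}

We will pass from one K\"ahler form to another in three ways.

\begin{lemma}\label{lem:moser}
\begin{enumerate}[label=(\alph*)]
\item Let $\phi,\psi$ be K\"ahler potentials on a complex manifold $Y$, with $\phi-\psi\to+\infty$ at infinity. Then every compact subset of $(Y,dd^c\psi)$ embeds symplectically into $(Y,dd^c\phi)$.
\item Let $\psi_\tau$ be K\"ahler potentials on open sets $Y_\tau$ which exhaust $Y$ as $\tau\to0$, converging in $C^\infty_{\mathrm{loc}}$ to a K\"ahler potential $\psi_0$. Then every compact subset of $(Y,dd^c\psi_0)$ embeds symplectically into $(Y_\tau,dd^c\psi_\tau)$ for small $\tau$.
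\item Let $(M,\omega)$ be compact K\"ahler, and let $D\subset M$ be a closed coordinate polydisc near which $\omega=dd^c\varrho$. Let $u$ be a K\"ahler potential near $D$, and let $K\subset\nt D$ be compact. Suppose that an $\omega$-psh function $\Phi$ on $M$ satisfies $u<\varrho+\Phi$ on $\partial D$ and $u>\varrho+\Phi$ on $K$. Then $(K,dd^cu)$ embeds symplectically into $(M,\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For large $C$, a regularized maximum of $\phi$ and $\psi+C$ is a K\"ahler potential which equals $\psi+C$ near the given compact set, and equals $\phi$ outside a larger one. Interpolate linearly with $\phi$ and apply Moser's argument, which has compact support.

(b) The Moser vector field of the linear interpolation from $\psi_0$ to $\psi_\tau$ tends to zero on compact sets. So for small $\tau$ its flow exists for unit time near the given set.

(c) By \cite{BK}, $\Phi$ is the decreasing limit of smooth functions $\Phi_l$ with $\omega+dd^c\Phi_l>0$. The first inequality holds with $\Phi_l$ in place of $\Phi$. By compactness of $K$, so does the second once $l$ is large. Take a regularized maximum of $\Phi_l$ and $u-\varrho$ on $D$, and extend it by $\Phi_l$. This gives a K\"ahler form which is cohomologous to $\omega$ and equals $dd^cu$ near $K$. By Moser's theorem it is symplectomorphic to $\omega$.
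\end{proof}

\section{Packing over a surface of positive genus}\label{sec:handle}

Put $m=n-1$, and write $p$ for the moment map of $\C^m$. In this section
\[
\Delta=\{p\in\R^m_{\geq0}\;:\;b_\nu\cdot p\leq c_\nu\text{ for all }\nu\},\qquad b_\nu\in\R^m_{\geq0},\quad c_\nu>0,
\]
is a compact polytope. We put $V=X_\Delta$ and $V^-=X_{\Delta^-}$. The faces $b_\nu\cdot p=c_\nu$ are called \emph{outer}, and a function of $p$ is called \emph{toric}. Our sign convention is $\iota_{X_Q}\omega=-dQ$.

\begin{lemma}[{Hamiltonian comparison, \cite[\S2]{OA1}}]\label{lem:comparison}
Let $P:\Delta\to\R$ be continuous and concave, with $\int_\Delta P>0$ and $\inf_{\Delta\setminus\tau\Delta}P>0$ for some $0<\tau<1$. Then there are a smooth toric function $K$ and a Hamiltonian isotopy $(q_u)_{u\in[0,1]}$ of $V$, starting at the identity, such that
\[
(K-P)\circ q_1<K\quad\text{on }V.
\]
The generating Hamiltonians $Q_u$ Poisson commute with $b_\nu\cdot p$ near the corresponding outer face, uniformly in $u$.
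\end{lemma}

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary. A one-form $\Gamma$ on $\Sigma\times V$ is \emph{horizontal} if it vanishes on vectors tangent to $V$. It is \emph{toric} if moreover it is given by a smooth family $\Gamma_p$ of one-forms on $\Sigma$ parametrized by $p\in\Delta$. Write $d_\Sigma$ for the differential along $\Sigma$. We have
\begin{equation}\label{eq:top}
(\omega_\std+d\Gamma)^{m+1}=(m+1)\,\omega_\std^m\wedge d_\Sigma\Gamma
\end{equation}
if $\Gamma$ is toric, because $\omega_\std^{m-1}\wedge dp_i\wedge dp_j=0$. The same identity holds if $\Gamma=G\,dt$ for a local coordinate $t$ on $\Sigma$ and an arbitrary function $G$.

\begin{proposition}[cf.~{\cite[\S3]{OA1}}]\label{prop:handle}
Suppose that $\Sigma$ has positive genus, and that $\Gamma$ is toric with $d_\Sigma\Gamma_p>0$ for all $p$. Let $H:\Delta\to\R_{>0}$ be continuous and concave, with $H(p)<\int_\Sigma d_\Sigma\Gamma_p$. Assume that
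\[
\{p\geq0:|p|\leq R_1\}\subset\Delta^-\qquad\text{and}\qquad\sum_iR_i^n<n!\int_\Delta H .
\]
Then $\bigsqcup_iB^{2n}(R_i)$ embeds symplectically into $(\nt\Sigma\times V^-,\ \omega_\std+d\Gamma)$.
\end{proposition}

\begin{proof}
Choose $r_i>R_i$ which still satisfy both assumptions, and put $h_i=\max(r_i-|p|,0)$. Then $h_i$ is convex and $\int_\Delta h_i=r_i^n/n!$. So Lemma~\ref{lem:comparison} applies to $P=H-\sum_ih_i$. With $F=-K$, its conclusion reads
\begin{equation}\label{eq:gap}
F\circ q_1^{-1}<F+H-\sum_ih_i .
\end{equation}

\textbf{Step 1: allowed deformations.}
Let $\Gamma_\lambda$ be a path of horizontal forms, constant near $\partial\Sigma$, such that each $\Omega_\lambda=\omega_\std+d\Gamma_\lambda$ is symplectic. Suppose that, in a fixed collar of each outer face, the coefficients of $\Gamma_\lambda$ Poisson commute with $\ell_\nu=b_\nu\cdot p$. We claim that the forms $\Omega_\lambda$ are symplectomorphic on $\nt\Sigma\times V^-$.

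The Moser field $Z$, defined by $\iota_Z\Omega_\lambda=-\dot\Gamma_\lambda$, vanishes near $\partial\Sigma$. Let $X_\nu$ be the vertical Hamiltonian field of $\ell_\nu$. In the collar we have $\iota_{X_\nu}d\Gamma_\lambda=L_{X_\nu}\Gamma_\lambda=0$, and hence $\iota_{X_\nu}\Omega_\lambda=-d\ell_\nu$. It follows that $d\ell_\nu(Z)=-\dot\Gamma_\lambda(X_\nu)=0$ there. So trajectories of $Z$ cannot reach an outer face, and the flow is complete. This proves the claim.

\textbf{Step 2: moving the area into an annulus.}
Choose a nonseparating annulus $N=[0,2]_s\times(\R/\Z)_t\subset\nt\Sigma$, oriented by $ds\wedge dt$. Since it is nonseparating, there is a closed one-form $\eta$, compactly supported in $\nt\Sigma$, which equals $dt$ near $N$. Choose a smooth toric function $\widehat H$ and a number $\delta>0$ with
\[
H<\widehat H,\qquad \widehat H+2\delta<\int_\Sigma d_\Sigma\Gamma_p .
\]
Let $\chi(s)$ be a smooth nondecreasing function which is $0$ for $s\leq1$ and $1$ for $s\geq2$.

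There is a smooth family of positive area forms $\sigma_p$ on $\Sigma$ which have the same total area as $d_\Sigma\Gamma_p$, equal $d_\Sigma\Gamma_p$ near $\partial\Sigma$, and equal $(\delta+\chi'\widehat H)\,ds\wedge dt$ near $N$. Adding to $\Gamma_p$ a compactly supported primitive of $\sigma_p-d_\Sigma\Gamma_p$, chosen smoothly in $p$, gives a toric form $\Gamma'$ with $d_\Sigma\Gamma'_p=\sigma_p$. Near $N$ it differs from $(\delta s+\chi\widehat H)\,dt$ by a form $c(p)\,dt+d_\Sigma f_p$. After subtracting $c(p)\eta$ and the differential of a cutoff of $f_p$, we may assume that
\[
\Gamma'=(\delta s+\chi(s)\widehat H)\,dt\quad\text{near }N .
\]
By \eqref{eq:top}, the linear path from $\Gamma$ to $\Gamma'$ is allowed in Step 1.

\textbf{Step 3: inserting the isotopy.}
Let $\beta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For $\lambda,\kappa\in[0,1]$ put $u(s)=\lambda\beta(s)$, and define
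\[
\Gamma_{\lambda,\kappa}=
\begin{cases}
\Gamma'+\kappa F\eta&\text{outside }N,\\[2pt]
-u'Q_u\,ds+\big(\delta s+\kappa F\circ q_u^{-1}\big)\,dt&\text{for }0\leq s\leq1,\\[2pt]
\big(\delta s+(1-\chi)\kappa F\circ q_\lambda^{-1}+\chi(\kappa F+\widehat H)\big)\,dt&\text{for }1\leq s\leq2 .
\end{cases}
\]
The pieces fit together smoothly, and $\Gamma_{0,0}=\Gamma'$. Near each outer face the coefficients commute with $\ell_\nu$, since there $q_u$ commutes with the flow of $\ell_\nu$.

Consider the form $\omega_\std+d\Gamma_{\lambda,\kappa}$. Outside $N$ it is symplectic by \eqref{eq:top}. For $0\leq s\leq1$ it is the pullback of the symplectic form $\omega_\std+d((\delta s+\kappa F)dt)$ under $(s,t,z)\mapsto(s,t,q_{u(s)}^{-1}z)$. For $1\leq s\leq2$ it is symplectic provided that
\[
\widehat H+\kappa\,(F-F\circ q_\lambda^{-1})>0 .
\]
This holds for $\kappa=0$. By \eqref{eq:gap} it holds for $\lambda=\kappa=1$, and hence for $\lambda=1$ and all $\kappa$. So we can first raise $\lambda$ to $1$, and then raise $\kappa$ to $1$. By Step 1, it suffices to pack the balls for $\Gamma_{1,1}$.

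\textbf{Step 4: stacking the balls.}
For $1\leq s\leq2$ write $\Gamma_{1,1}=(v+\delta)\,dt$. The function $v$ is strictly increasing in $s$, and runs from $F\circ q_1^{-1}$ to $\delta+F+\widehat H$. Using $v$ as a coordinate in place of $s$, we find a symplectically embedded copy of
\[
\{(z,v,t)\in V^-\times\R\times(0,1)\;:\;F(q_1^{-1}z)<v<F(z)+H(z)\},
\]
with the form $\omega_\std+dv\wedge dt$. Since \eqref{eq:gap} is strict and $V$ is compact, there are smooth toric functions $F_1,\dots,F_k$ with
\[
F\circ q_1^{-1}<F_1,\qquad F_i+h_i<F_{i+1},\qquad F_k+h_k<F+H .
\]
The layers $\{F_i<v<F_i+h_i\}$ are pairwise disjoint. The $i$th layer is the image of $\{0<v<h_i(p),\ 0<t<1\}$ under the symplectic map
\[
(p,\theta,v,t)\mapsto(p,\ \theta-t\nabla F_i(p),\ v+F_i(p),\ t).
\]
Finally, there is an area preserving embedding $(v,t):B^2(R_i)\to\R_{>0}\times(0,1)$ with $v(w)<\pi|w|^2+r_i-R_i$ (see \cite[\S3.1]{Sc}). Its product with the identity of $\C^m$ maps $B^{2n}(R_i)$ into $\{0<v<h_i(p),\ 0<t<1\}$.
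\end{proof}

\section{Degenerating along a curve}\label{sec:degeneration}

Let $Y$ be a smooth irreducible quasi-projective variety of dimension $n=m+1$, equipped with an \'etale map
\[
(y,x)=(y_1,\dots,y_m,x):Y\to\C^n .
\]
Let $W$ be a finite dimensional space of regular functions on $Y$. Given $\xi\in Y$, expand a nonzero $f\in W$ in powers of $y-y(\xi)$ and $x-x(\xi)$. Its \emph{leading exponent} at $\xi$ is the lexicographically smallest exponent $(p,l)\in\Z^m_{\geq0}\times\Z_{\geq0}$ which occurs. By Gaussian elimination, the set $S(\xi)$ of leading exponents has exactly $\dim W$ elements.

The next lemma is a classical fact about generalized Wronskians.

\begin{lemma}\label{lem:staircase}
For $\xi$ in a nonempty Zariski open set, $S(\xi)$ is independent of $\xi$ and is downward closed in $\Z^n_{\geq0}$.
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_d$ be a basis of $W$, and put $v_\alpha=(\partial^\alpha w_1,\dots,\partial^\alpha w_d)$. Then $\alpha\in S(\xi)$ exactly when $v_\alpha(\xi)$ is not a linear combination of the $v_\beta(\xi)$ with $\beta<\alpha$.

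Define $S$ by the same condition on the $v_\alpha$, over the field of rational functions on $Y$. The $v_\alpha$ with $\alpha\in S$ form a basis. By Cramer's rule, $S(\xi)=S$ wherever their determinant is nonzero.

If $\alpha\notin S$, differentiate a relation $v_\alpha=\sum_{\beta<\alpha}a_\beta v_\beta$ in the $j$th variable. This expresses $v_{\alpha+e_j}$ in terms of the $v_\beta$ and $v_{\beta+e_j}$ with $\beta<\alpha$. All these indices are smaller than $\alpha+e_j$, so $\alpha+e_j\notin S$.
\end{proof}

\begin{proposition}\label{prop:series}
Let $r,\delta>0$ and $N\in\Z_{\geq1}$, with $Nr$ and $N\delta$ integers. Assume the following.
\begin{enumerate}[label=(\roman*)]
\item For all $\xi$ in some nonempty open subset of $Y$ (in the classical topology), the component through $\xi$ of the fiber of $y$ has positive genus.
\item For some nowhere vanishing regular function $g$, we have $g\,y^px^l\in W$ whenever $|p|\leq Nr$ and $l\leq N\delta$.
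\item We have $R_1<r$ and $\displaystyle\sum_iR_i^n<\frac{n!\,\dim W}{(N+m/r+1/\delta)^n}$.
\end{enumerate}
Then $W$ has a basis $(f_\beta)$ such that $\bigsqcup_iB^{2n}(R_i)$ embeds symplectically into $(Y,dd^c\psi)$, where $\psi=\frac1N\log\sum_\beta|f_\beta|^2$.
\end{proposition}

\noindent By (ii), $\psi$ is a K\"ahler potential for every choice of basis.

\begin{proof}
Choose $\xi$ as in both (i) and Lemma~\ref{lem:staircase}. Condition (ii) is invariant under adding constants to $y$ and $x$, so we may assume that $y(\xi)=0$ and $x(\xi)=0$. Let $C$ be the component of $\{y=0\}$ through $\xi$, and put $S=S(\xi)$.

\textbf{Step 1: the polytope.}
Put $\Pi=\frac1N\conv(S)$ and $\Delta=\{p:(p,0)\in\Pi\}$. Both are downward closed. So $\Delta$ is a polytope of the kind considered in \S\ref{sec:handle}, and
\[
\Pi=\{(p,l)\;:\;p\in\Delta,\ 0\leq l\leq H_0(p)\}
\]
for a continuous concave function $H_0$.

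By (ii), $\Pi$ contains the prism $\{|p|\leq r,\ l\leq\delta\}$. In particular it contains the cube $[0,1/c]^n$, where $c=m/r+1/\delta$. Therefore $S+[0,1]^n\subset(N+c)\Pi$, which gives $\dim W\leq(N+c)^n|\Pi|$. By (iii),
\[
\sum_iR_i^n<n!\,|\Pi|=n!\int_\Delta H_0 .
\]
Choose $\lambda<1$ close to $1$ and put $\Delta'=\lambda\Delta$. By concavity, $H_0\geq(1-\lambda)\delta$ on $\Delta'$. For small $e>0$, the function $H=H_0-e$ is then positive on $\Delta'$, and we can arrange that
\begin{equation}\label{eq:hyp}
\{p\geq0:|p|\leq R_1\}\subset(\Delta')^-,\qquad\sum_iR_i^n<n!\int_{\Delta'}H .
\end{equation}

\textbf{Step 2: the limiting potential.}
For each $\beta=(p,l)\in S$, pick $w_\beta\in W$ with leading exponent $\beta$. For $\beta=0,e_1,\dots,e_n$ we pick $g,gy_1,\dots,gy_m,gx$ respectively. The restriction $g_\beta$ of $\partial_y^pw_\beta/p!$ to $C$ is a regular function which vanishes to order exactly $l$ at $\xi$. The derivatives $\partial_y^{p'}w_\beta$ with $p'<p$ vanish identically on $C$.

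Let $\Sigma\subset C$ be a compact connected surface with boundary, of positive genus, which contains $\xi$ in its interior and contains no other zero of any $g_\beta$. It is obtained by removing finitely many small discs from the smooth completion of $C$. Let $\Sigma^+$ be a relatively compact open neighborhood of $\Sigma$ in $C$. The flows of the commuting holomorphic vector fields $\partial/\partial y_j$ identify $\Sigma^+\times\{y\text{ small}\}$ with an open subset of $Y$. In these coordinates,
\[
w_\beta(\zeta,y)=g_\beta(\zeta)\,y^p+(\text{lexicographically larger powers of }y).
\]

Choose positive integers $\gamma_1\gg\dots\gg\gamma_m$ so that $\gamma\cdot p'>\gamma\cdot p$ whenever $(p,l)\in S$ and $p'>p$. For $\sigma,\tau>0$, consider the basis
\[
f_\beta=\sigma^{-l}\tau^{-\gamma\cdot p}\,w_\beta .
\]
Substitute $y_j=\tau^{\gamma_j}y'_j$ and let $\tau\to0$. Then $f_\beta$ converges to $\sigma^{-l}g_\beta\,(y')^p$ locally uniformly on $\Sigma^+\times\C^m$. Since $g_0=g$ has no zeros, the corresponding potentials $\psi$ converge in $C^\infty_{\mathrm{loc}}$ to
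\[
\psi_\sigma(\zeta,y')=\frac1N\log\sum_{(p,l)\in S}\sigma^{-2l}\,|g_{(p,l)}(\zeta)|^2\,|(y')^p|^2 .
\]
The terms $\beta=0,e_1,\dots,e_n$ show that $\psi_\sigma$ is a K\"ahler potential. By Lemma~\ref{lem:moser}(b), it suffices to pack the balls into $(\nt\Sigma\times\C^m,dd^c\psi_\sigma)$ for one value of $\sigma$.

\textbf{Step 3: the areas.}
If $(p,l)\in S$, then $(p,0)\in S$, and $g_{(p,0)}$ has no zeros on $\Sigma$. So for every $\zeta\in\Sigma$, the function $\psi_\sigma(\zeta,\cdot)$ is a potential as in Lemma~\ref{lem:toric}(b), with polytope $\Delta$. Applying that lemma fiberwise identifies $\Sigma\times\C^m$ with $\Sigma\times X_{\Delta^-}$. Under this identification,
\[
d^c\psi_\sigma=\sum_jp_j\,d\theta_j+\Gamma,
\]
where $\Gamma$ is the component of $d^c\psi_\sigma$ along $\Sigma$. This is a toric horizontal form, and $d_\Sigma\Gamma_p>0$ by \eqref{eq:top}. By \eqref{eq:hyp} and Proposition~\ref{prop:handle}, it remains to show that for small $\sigma$
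\begin{equation}\label{eq:area}
\int_\Sigma d_\Sigma\Gamma_p>H(p)\qquad\text{for all }p\in\Delta'.
\end{equation}

Near $\xi$, use the coordinate $x'=x/\sigma$ on $\Sigma$. As $\sigma\to0$, the potential $\psi_\sigma$ converges in $C^\infty_{\mathrm{loc}}$ to the toric potential
\[
\frac1N\log\sum_{(p,l)\in S}c_{p,l}\,|(y')^p|^2|x'|^{2l}
\]
on $\C^n$, with all $c_{p,l}>0$. For this limit, the area of the disc $\{|x'|\leq T\}$ at moment $p$ equals the last moment coordinate on its boundary. The moment image is $\Pi^-$ by Lemma~\ref{lem:toric}(b), so this area increases to $H_0(p)$ as $T\to\infty$. By Dini's theorem, we can fix $T$ so that it exceeds $H=H_0-e$ on all of $\Delta'$.

The fiberwise moment maps converge together with their derivatives. Hence for small $\sigma$ the same inequality holds for the integral of $d_\Sigma\Gamma_p$ over the disc $\{|x|\leq\sigma T\}$ around $\xi$. Since $d_\Sigma\Gamma_p$ is positive on the rest of $\Sigma$, this proves \eqref{eq:area}.
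\end{proof}

\section{Proof of main theorem}\label{sec:main}

We first treat toric domains, and then show that they fill every compact K\"ahler manifold.

\subsection{Packings of toric domains}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
The case $k=1$ is trivial, so let $k\geq2$. After multiplying all the $a_j$ by a factor slightly less than $1$, we can find a compact convex set $\Omega'\subset\Omega$ which contains the closed simplex $\{\sum_j\mu_j/a_j\leq1\}$ and satisfies $n!\,|\Omega'|>\sum_iR_i^n$.

Put $b'=\min(a_1,b)$. The hypotheses give $R_2/b'+(R_1-R_2)/a_n<1$; indeed, if $b'=a_1$ then the left side is at most $R_1/a_1$. So we can choose rational numbers $\rho>R_1$, $r>R_2$ and $\delta>0$ with $r\leq\rho<a_1$ and
\begin{equation}\label{eq:choices}
\frac r{b'}+\frac{\rho-r+\delta}{a_n}<1,\qquad\sum_{i\geq2}R_i^n<n!\,|\Omega'|-\rho^n .
\end{equation}
We embed $B^{2n}(R_1)$ by inclusion. It remains to pack the other balls into $X_\Omega\setminus B^{2n}(R_1)$.

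\textbf{Step 1: the curves.}
Give $z_j$ the weight $1/a_j$. We choose polynomials $Q_1,\dots,Q_{n-1}$ which vanish at the origin and have weighted degree at most $1/b'$, as follows.
\begin{itemize}
\item If $b=a_{n-2}/2$, put $Q_j=z_j$ for $j\leq n-3$. Let $Q_{n-2},Q_{n-1}$ be generic quadratic polynomials in $z_{n-2},z_{n-1},z_n$ without constant term. They define a smooth quartic curve of genus one in $\CP^3$.
\item Otherwise, put $Q_j=z_j$ for $j\leq n-2$, and $Q_{n-1}=z_{n-1}^2-z_n^3+z_n$.
\end{itemize}
In both cases, for all small $c\in\C^{n-1}$, the equations $Q_j=c_jz_n$ cut out transversally an affine curve of genus one on which $z_n$ is nonconstant. Put
\[
y_j=Q_j/z_n,\qquad x=z_n,
\]
and let $Y\subset\{z_n\neq0\}$ be the locus where $(y,x)$ is \'etale. Then condition (i) of Proposition~\ref{prop:series} holds.

\textbf{Step 2: the linear series.}
For $N$ large and sufficiently divisible, put
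\[
A=\{\alpha\in N\Omega'\cap\Z^n\;:\;|\alpha|\geq N\rho\},\qquad W=\operatorname{span}\{z^\alpha:\alpha\in A\},\qquad g=z_n^{N\rho}.
\]
For $|p|\leq Nr$ and $l\leq N\delta$, the function
\[
g\,y^px^l=z_n^{N\rho-|p|+l}\prod_jQ_j^{p_j}
\]
is a polynomial which vanishes to order at least $N\rho$ at the origin. Since $b'\leq a_n$, its weighted degree is at most
\[
\frac{|p|}{b'}+\frac{N\rho-|p|+l}{a_n}\leq N\Big(\frac r{b'}+\frac{\rho-r+\delta}{a_n}\Big)<N .
\]
So it belongs to $W$, and condition (ii) holds.

Moreover $n!\,\dim W/N^n\to n!\,|\Omega'|-\rho^n$ as $N\to\infty$. By \eqref{eq:choices}, condition (iii) holds for the balls of areas $R_2,\dots,R_k$ once $N$ is large. Proposition~\ref{prop:series} packs these balls into $(Y,dd^c\psi)$, where $\psi=\frac1N\log\sum|f_\beta|^2$ for some basis $(f_\beta)$ of $W$.

\textbf{Step 3: back to the toric domain.}
For large $N$, the space $W$ contains $z_j^{N\rho}$ and $z_j^{N\rho}z_i$ for all $i,j$. Hence $\psi$ is a K\"ahler potential on all of $\C^n\setminus\{0\}$. It differs by a bounded function from $\phi_0=\frac1N\log\sum_{\alpha\in A}|z^\alpha|^2$. Fix $\Lambda>\max_{\Omega'}|\mu|$, and for small $e>0$ put
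\[
\phi=(1-e)\phi_0+e\Lambda\log(1+|z|^2).
\]
Then $\phi-\psi\to+\infty$ both as $z\to0$ and as $z\to\infty$. By Lemma~\ref{lem:moser}(a), the packing transfers to $(\C^n\setminus\{0\},dd^c\phi)$.

By Lemma~\ref{lem:toric}(a), the latter embeds into $\C^n$ with moment image contained in
\[
(1-e)\big(\Omega'\cap\{|\mu|\geq\rho\}\big)+e\Lambda\,\{\mu\geq0:|\mu|\leq1\}.
\]
For small $e$, this set lies in $\Omega\cap\{|\mu|>R_1\}$.
\end{proof}

\subsection{Filling a K\"ahler manifold by a toric domain}

We recall transcendental Okounkov bodies. Let $Z$ be a compact K\"ahler manifold of dimension $n$, with a flag of connected submanifolds $Z\supset Z_1\supset\dots\supset Z_n=\{\mathrm{pt}\}$. Choose local coordinates with $Z_j=\{w_1=\dots=w_j=0\}$.

Let $T$ be a K\"ahler current with analytic singularities. Near $Z_n$ it has a potential $c\log\sum_l|F_l|^2+O(1)$, with $c>0$ and finitely many holomorphic functions $F_l$. Its \emph{valuation} $\nu(T)\in\R^n_{\geq0}$ is $c$ times the lexicographically smallest exponent occurring in any of the $F_l$. Equivalently, $\nu_1$ is the Lelong number of $T$ along $Z_1$, $\nu_2$ is that of $(T-\nu_1[Z_1])|_{Z_1}$ along $Z_2$, and so on.

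\begin{theorem}[\cite{DRWXZ}]\label{thm:okounkov}
Let $\xi$ be a big $(1,1)$-class on $Z$. The closure of the set of valuations of K\"ahler currents with analytic singularities in $\xi$ is a convex body of Lebesgue measure $\operatorname{vol}(\xi)/n!$.
\end{theorem}

\noindent If $\xi$ is also nef, then $\operatorname{vol}(\xi)=\xi^n$. For classes of line bundles, the theorem reduces to the volume formula for ordinary Okounkov bodies \cite{LM}.

\begin{proposition}\label{prop:filling}
Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq2$. Let $0<t<\eps(M,\omega)$ and $v<\Vol(M)$. Then there is a convex polytope $\Pi\subset\R^n_{\geq0}$, containing $\{\mu\geq0:|\mu|\leq t\}$ and with $n!\,|\Pi|>v$, such that every compact subset of $X_{\Pi^-}$ embeds symplectically into $M$.
\end{proposition}

\begin{proof}
Choose $t<t_1<t_2$ and a point of $M$ such that $\pi^*[\omega]-t_2[E]$ is K\"ahler on the blowup $\widetilde M$. Take coordinates $z$ on a small closed ball centered at this point, and write $\omega=dd^c\varrho$ there.

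\textbf{Step 1: potentials for the simplex.}
There is an $\omega$-psh function $\vartheta$ on $M$ which is smooth away from $z=0$ and satisfies $\vartheta=t_2\log|z|^2+O(1)$. Fix $\eta>0$ with $t_1(1+\eta)<t_2$. For large $C$, the function
\[
t_1\log\big(|z_j|^2+|z|^{2+2\eta}\big)-\varrho-C
\]
is smaller than $\vartheta$ near the boundary of the ball, and is larger than $\vartheta$ near $0$. Taking the maximum with $\vartheta$ gives an $\omega$-psh function $\varphi_j$ on $M$ with
\begin{equation}\label{eq:simplex}
\varrho+\varphi_j=t_1\log\big(|z_j|^2+|z|^{2+2\eta}\big)-C\quad\text{near }0 .
\end{equation}

\textbf{Step 2: potentials for the volume.}
On $\widetilde M$ take the coordinates $w_1=z_n$ and $w_{j+1}=z_j/z_n$ for $j<n$. They determine a flag consisting of $E$ and linear subspaces of $E$. We have $z^\alpha=w^\nu$ for $\nu=(|\alpha|,\alpha_1,\dots,\alpha_{n-1})$, and we use this unimodular change of variables to regard valuations as exponents $\alpha$.

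For a current $T$ in the class $\pi^*[\omega]$, the restriction of $T-\nu_1[E]$ to $E\cong\CP^{n-1}$ is positive of degree $\nu_1$. Hence $\nu_2+\dots+\nu_n\leq\nu_1$, that is, $\alpha\in\R^n_{\geq0}$.

The class $\pi^*[\omega]$ is nef and big, with volume $\Vol(M)$. By Theorem~\ref{thm:okounkov}, there are finitely many currents in this class whose exponents $\alpha^i$ lie in the interior of the Okounkov body and have a convex hull of measure greater than $v/n!$. In particular all coordinates of each $\alpha^i$ are positive. These currents descend to $\omega$-psh functions $\varphi^i$ on $M$.

Put $\Pi_1=\conv(0,t_1e_1,\dots,t_1e_n,\alpha^1,\alpha^2,\dots)$. For $\lambda<1$ close to $1$, we can choose a rational polytope $\Pi\subset\lambda\Pi_1$ which contains $\{\mu\geq0:|\mu|\leq t\}$ and has $n!\,|\Pi|>v$. For large divisible $N$, put
\[
u(\zeta)=\frac1N\log\sum_{\alpha\in N\Pi\cap\Z^n}|\zeta^\alpha|^2,\qquad
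h(\zeta)=\max_{i,j}\big\{0,\ t_1\log|\zeta_j|^2,\ \log|\zeta^{\alpha^i}|^2\big\},
\]
where $|\zeta^\alpha|=\prod_j|\zeta_j|^{\alpha_j}$. By Lemma~\ref{lem:toric}, $(\C^n,dd^cu)$ is symplectomorphic to $X_{\Pi^-}$. Since $u\leq\lambda h+O(1)$, we have
\begin{equation}\label{eq:growth}
h-u\to+\infty\quad\text{as }\zeta\to\infty .
\end{equation}

\textbf{Step 3: rescaling.}
For small $\kappa\in(0,\eta)$, put $\gamma_n=1$ and $\gamma_j=1+\kappa^j$ for $j<n$. Use the rescaled coordinates $z_j=\tau^{\gamma_j}\zeta_j$, and consider the $\omega$-psh function
\[
\Phi_\tau=\max_{i,j}\big\{0,\ \ \varphi_j-t_1\gamma_j\log\tau^2,\ \ \varphi^i-(\gamma\cdot\alpha^i)\log\tau^2\big\}
\]
on $M$.

The coordinates $w$ scale with weights $(1,\kappa,\dots,\kappa^{n-1})$. If $\kappa$ is small enough, then for each of our finitely many currents the lexicographically smallest exponent is the unique exponent of least weight. Hence there is a constant $C_1$ with the following property. On any compact subset of $(\C^*)^n$, and for all small enough $\tau$,
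\[
\big|\,\varrho+\varphi^i-(\gamma\cdot\alpha^i)\log\tau^2-\log|\zeta^{\alpha^i}|^2\,\big|\leq C_1 .
\]
The constant $C_1$ does not depend on the compact set. Next, by \eqref{eq:simplex} and $\gamma_j<1+\eta$, on any compact subset of $\C^n$ we have
\[
\varrho+\varphi_j-t_1\gamma_j\log\tau^2=t_1\log\big(|\zeta_j|^2+o(1)\big)-C,
\]
where the term $o(1)$ is nonnegative and uniform as $\tau\to0$.

After enlarging $C_1$, we obtain the following on any fixed closed polydisc $D\subset\C^n$ centered at $0$, for all small $\tau$:
\begin{equation}\label{eq:bounds}
h-C_1\ \leq\ \varrho+\Phi_\tau\ \leq\ \max_Dh+C_1 .
\end{equation}
For the lower bound, note that the set $\{\zeta\in D:|\zeta^{\alpha^i}|\geq1\}$ is a compact subset of $(\C^*)^n$, because all coordinates of $\alpha^i$ are positive. The upper bound holds on the distinguished boundary of $D$, and hence on $D$ by the maximum principle.

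\textbf{Step 4: gluing.}
Let $K\subset\C^n$ be a closed polydisc centered at $0$. Choose $C_2$ with $u+C_2>\max_Kh+C_1$ on $K$. By \eqref{eq:growth}, there is a larger polydisc $D$ with $u+C_2<h-C_1$ on $\partial D$. Apply \eqref{eq:bounds} to both $K$ and $D$. For small $\tau$, the functions $u+C_2$ and $\Phi_\tau$ then satisfy the hypotheses of Lemma~\ref{lem:moser}(c). So $(K,dd^cu)$ embeds symplectically into $M$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $t$ with $R_1+R_2<t<\eps(M,\omega)$, and put $v=\sum_iR_i^n$. Let $\Pi$ be given by Proposition~\ref{prop:filling}. Theorem~\ref{thm:toric} applies to $\Omega=\Pi^-$ with $a_1=\dots=a_n=t$, and gives a packing of $X_{\Pi^-}$. The image of this packing has a compact neighborhood in $X_{\Pi^-}$, which embeds into $M$.
\end{proof}

\section{Sharp packing criteria}\label{sec:sharp}

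\begin{proof}[Proof of Corollary~\ref{cor:equal}]
Suppose that $k\geq2^n\Vol(M)/\eps(M,\omega)^n$ and $kR^n<\Vol(M)$. Then $2R<\eps(M,\omega)$, so Theorem~\ref{thm:main} packs $k$ balls of area $R$. For the remaining claims, the Seshadri constant of an ample line bundle at a very general point is at least $1/n$ by \cite{EKL}. It is at least $1$ if the bundle is also globally generated \cite[\S5.1]{La}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:toric}]
By convexity, $\Omega$ contains the simplex $\{\sum_j\mu_j/a_j<1\}$. The volume inequality is necessary. So is $R_1<a_1$, by the nonsqueezing theorem. In case (b) we have $X_\Omega\subset\nt B^{2n}(a_n)$, so $R_1+R_2<a_n$ is necessary by Gromov's two ball theorem.

For sufficiency we check the last hypothesis of Theorem~\ref{thm:toric}. In case (a) we have $b\geq a_1$, so its left side is at most $R_1/a_1$. In case (b) we have $b\geq a_n/2$, so its left side is at most $(R_1+R_2)/a_n$.
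\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
Let $s_0,\dots,s_n$ be generic linear forms. Put $y_j=s_j/s_0$ for $1\leq j\leq n-1$, and $x=s_n/s_0$. Let $Y\subset M\cap\{s_0\neq0\}$ be the locus where $(y,x)$ is \'etale. The generic fiber of $y$ is an open subset of a generic linear curve section, so condition (i) of Proposition~\ref{prop:series} holds.

Choose a rational number $r\in(R_1,1)$, and put $\delta=1-r$. For large divisible $N$, put $W=s_0^{-N}H^0(M,\mathcal O(N))$ and $g=1$. Condition (ii) is clear, and condition (iii) holds because $n!\,\dim W/N^n\to\deg M$. For any basis of $W$, the form $dd^c\psi$ extends to a K\"ahler form on $M$ in the hyperplane class. So the packing given by Proposition~\ref{prop:series} transfers to the given form by Moser's theorem.

Now suppose that $M$ is covered by lines. The lines through a very general point are free, and they cannot degenerate since they have minimal degree. They therefore contribute to a nonzero genus zero Gromov--Witten invariant with a point constraint (see \cite[Thm.~4.2.10]{Ko}). Gromov's nonsqueezing argument then bounds the Gromov width of $M$ by $1$. Since an embedding of a closed ball extends to a slightly larger ball, this gives $R_1<1$.
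\end{proof}

\end{document}
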